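\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\hess}{\sqrt{-1}\partial\bar\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sh}{Sh}

\title[K\"ahler hyperbolicity and the cotangent bundle]{K\"ahler hyperbolicity, product sets and bigness of the cotangent bundle}
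\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1991, Gromov proved that a K\"ahler hyperbolic manifold $X$ has big canonical bundle. We prove that its cotangent bundle is big as well, provided that $\pi_1(X)$ is word-hyperbolic or, more generally, an iterated extension of acylindrically hyperbolic groups. In particular, every compact K\"ahler manifold with the homotopy type of a closed negatively curved manifold has big cotangent bundle. No linear representation of $\pi_1(X)$ is used. We deduce the result from an inequality, valid for every Galois covering of a projective manifold, which bounds the size of certain product sets in the covering group by the number of twisted symmetric differentials. The other ingredients are a Monge--Amp\`ere estimate and a product theorem for acylindrically hyperbolic groups.
\end{abstract}

\maketitle
\tableofcontents

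\section{Introduction}

\subsection{Main theorem}
Following Gromov \cite{Gro91}, a compact complex manifold $X$ is \emph{K\"ahler hyperbolic} if it has a K\"ahler form whose pullback to the universal cover is the differential of a bounded smooth $1$-form. Gromov showed that such a manifold is projective and that $K_X$ is big. One may ask for the corresponding property of the cotangent bundle.

\begin{question}\label{q:main}
Is the cotangent bundle of a K\"ahler hyperbolic manifold big?
\end{question}

Recall that the cotangent bundle $\Omega_X$ of a projective $n$-fold is \emph{big} if the line bundle $\mathcal O(1)$ on the space $\mathbb P(\Omega_X)$ of its rank one quotients is big. Equivalently, $h^0(X,\Sym^k\Omega_X)$ has the largest possible order of growth, namely $k^{2n-1}$. Question~\ref{q:main} is thus a strong form, for this class of manifolds, of Esnault's question whether an infinite fundamental group forces the existence of a nonzero symmetric differential (see \cite{BKT13}).

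Let us call a group \emph{admissible} if it has a finite subnormal series in which every quotient is finite or acylindrically hyperbolic in the sense of \cite{Osi16}. Non-elementary word-hyperbolic groups are admissible. So are all groups that are not virtually cyclic and are hyperbolic relative to proper subgroups, and so are finite products and extensions of admissible groups. We answer Question~\ref{q:main} for these groups.

\begin{thmx}\label{main}
Let $X$ be a K\"ahler hyperbolic manifold.
\begin{enumerate}[label=\rm(\roman*)]
\item If $\pi_1(X)$ is admissible, then $\Omega_X$ is big.
\item If $\pi_1(X)$ is word-hyperbolic, then $\Omega_Y$ is big for every smooth projective variety $Y$ with a morphism $Y\to X$ that is generically finite onto its image.
\end{enumerate}
\end{thmx}

A compact K\"ahler manifold with word-hyperbolic fundamental group and with $\pi_2=0$ is K\"ahler hyperbolic \cite[\S0.3]{Gro91}. So Theorem~\ref{main} gives a purely topological criterion: \emph{if a compact K\"ahler manifold is aspherical with word-hyperbolic fundamental group, for instance if it is homotopy equivalent to a closed Riemannian manifold of negative curvature, then it has big cotangent bundle, and so does a resolution of each of its positive-dimensional subvarieties.}

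The method also applies to some manifolds that need not be K\"ahler hyperbolic.

\begin{thmx}\label{main2}
Let $X$ be a smooth projective variety with admissible fundamental group. If $X$ has maximal Albanese dimension, or carries a K\"ahler metric of nonpositive sectional curvature, then $\Omega_X$ is big.
\end{thmx}

In the case of nonpositive curvature, the hypothesis on the group holds whenever the metric has geometric rank one (see \cite{Sis18} and \cite[\S8]{Osi16}).

We do not answer Question~\ref{q:main} for an arbitrary fundamental group. The hypothesis on the group enters at one place only, through a lower bound for the size of product sets. The two analytic results, Theorems~\ref{thm:upper} and~\ref{thm:lower}, hold for all groups. The strategy is summarized at the beginning of Section~\ref{sec:proof}.

\subsection{History and relation to earlier work}
Gromov's theorem on $K_X$ rests on the $L^2$-index theorem and on a vanishing theorem for $L^2$ harmonic forms. Chen and Yang \cite{CY18} studied compact K\"ahler manifolds homotopy equivalent to negatively curved ones, and showed that $K_X$ is ample. These results concern $K_X$ and the exterior powers of $\Omega_X$, to which Hodge theory applies.

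For symmetric powers, Brunebarbe, Klingler and Totaro \cite{BKT13} answered Esnault's question when $\pi_1(X)$ has a finite-dimensional representation with infinite image. They also proved that $\Omega_X$ is big if $X$ has a K\"ahler metric of nonpositive bisectional curvature whose holomorphic sectional curvature is negative at some point. Bigness is known, too, when $X$ carries a variation of Hodge structure with generically immersive period map \cite{BKT13,Bru18,BC20}. These bigness theorems come from the curvature of a metric on the tangent bundle. In the setting of Theorem~\ref{main}, neither such a metric nor a linear representation is given.

We work instead on the covering of $X\times X$ attached to the diagonal. The idea of comparing sections on a covering with sections on the formal neighborhood of a compact submanifold is due to Napier and Ramachandran \cite{NR98}, in their approach to Nori's weak Lefschetz theorem \cite{Nor83}. Theorem~\ref{thm:upper} is a quantitative form of this comparison. Product sets appear in it through an elementary analogue of the product property of extremal functions (cf.\ \cite{EP97}). The proof of Theorem~\ref{thm:lower} combines Gromov's use of a bounded primitive with the iterated integration by parts of B{\l}ocki \cite{Blo93}.

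Growth of product sets was studied by Razborov \cite{Raz14} and Safin \cite{Saf11} in free groups, and by Delzant and Steenbock \cite{DS20} in groups acting on hyperbolic spaces. We need an almost quadratic estimate in which the middle factor is a fixed finite set, and we prove it in Section~\ref{sec:groups}. The proof uses a Schottky set, as in \cite{Gou22}, and the distinction between heavy and light edges of Sleator and Tarjan \cite{ST83}.

\subsection{Notation and conventions}
\begin{itemize}
\item Manifolds and coverings are connected. Varieties are complex and have positive dimension.
\item A function $\psi$ is \emph{$\omega$-psh} if it is quasi-plurisubharmonic and $\omega+\hess\psi\ge0$. If $s$ is a nonzero holomorphic section of a Hermitian line bundle with curvature form $\omega$, then $\log|s|^2$ is $\omega$-psh.
\item Bundles, forms and metrics keep their names when pulled back to a covering.
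\item $|A|$ is the cardinality of a set $A$. For subsets of a group, $ASB=\{asb\mid a\in A,\ s\in S,\ b\in B\}$.
\item $C$ and $c$ denote positive constants, which may change from line to line. They never depend on the parameters $D$ and $k$ introduced below.
\end{itemize}

\section{Product sets and symmetric differentials}\label{sec:upper}

In this section and the next, $X$ is a smooth projective $n$-fold and $M\to X$ is a Galois covering with group $\Gamma$. Distances are measured with a fixed K\"ahler metric $\omega_0$ on $X$. We set
\[
Z:=(M\times M)/\Gamma,
\]
where $\Gamma$ acts diagonally. This is a covering of $X\times X$, and we give it the product metric $\omega_Z$, which is complete. The image $\Delta\subset Z$ of the diagonal of $M\times M$ is a compact submanifold isomorphic to $X$, with conormal bundle $\Omega_X$.

We first choose a line bundle by means of a standard interpolation lemma.

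\begin{lemma}\label{lem:interpolation}
There are a positive Hermitian line bundle $L$ on $X$ and a constant $C$ with the following property. For every finite set $E\subset Z$ whose points are at mutual distance at least $1$, there is a linear map
\[
I:\bigoplus_{p\in E}(L\boxtimes L)_p\longrightarrow H^0(Z,L\boxtimes L)
\]
such that $I(a)(p)=a_p$ for all $p\in E$, and $\sup_Z|I(a)|\le C|E|^{1/2}\max_p|a_p|$.
\end{lemma}

\begin{proof}
As $X\times X$ is compact, every $p\in Z$ is the center of a coordinate ball $\{|z_p|<1\}$, contained in the open metric ball of radius $1/2$ about $p$, on which $\omega_Z$ is comparable to the Euclidean metric uniformly in $p$. Let $\chi$ be a cut-off function on the unit ball of $\bC^{2n}$ that equals $1$ near $0$. Put
\[
\varphi:=2n\sum_{p\in E}\chi(z_p)\log|z_p|^2\le0 .
\]
The summands have disjoint supports, so $\hess\varphi\ge-C_0\omega_Z$ with $C_0$ independent of $E$. Take $L$ so positive that $(L\boxtimes L)\otimes K_Z^{-1}$ has curvature at least $(C_0+1)\omega_Z$.

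Extend each $a_p$ to a holomorphic section $\tilde a_p$ on the coordinate ball, with $|\tilde a_p|\le C|a_p|$ on the support of $\chi(z_p)$. This can be done linearly in $a_p$ and uniformly in $p$. Let $f:=\sum_p\chi(z_p)\tilde a_p$. The function $\varphi$ is uniformly bounded on $\supp\db f$. By the $L^2$-estimate on complete K\"ahler manifolds \cite[Th\'eor\`eme 5.1]{Dem82}, the solution $u$ of $\db u=\db f$ of minimal weighted norm satisfies
\[
\int_Z|u|^2e^{-\varphi}\le C\int_Z|\db f|^2e^{-\varphi}\le C\sum_p|a_p|^2 .
\]
Near $p\in E$, the section $u$ is holomorphic and $e^{-\varphi}=|z_p|^{-4n}$ is not integrable. Hence $u(p)=0$. Set $I(a):=f-u$. Its $L^2$-norm is at most $C(\sum|a_p|^2)^{1/2}$, and the mean value inequality on the coordinate balls gives the bound on its supremum.
\end{proof}

From now on we fix such an $L$ and denote its curvature form by $\omega$. We also fix a point $o\in M$, a closed metric ball $K$ centered at $o$ with $\Gamma K=M$, and a nonempty open metric ball $B_0\subset M$.

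\begin{definition}\label{def:A}
For $D\ge1$, let $\mathcal P(D)$ be the set of continuous $\omega$-psh functions $\psi\le0$ on $M$ such that $\psi\le-D$ on $B_0$. We put
\begin{align*}
U(D)&:=\{y\in M\mid \psi(y)\le-1\text{ for all }\psi\in\mathcal P(D)\},\\
A(D)&:=\{g\in\Gamma\mid gK\cap U(D)\neq\varnothing\}.
\end{align*}
\end{definition}

Thus $U(D)$ is the region to which smallness on $B_0$ necessarily propagates. Note that $B_0\subset U(D)\subset A(D)K$. The main result of this section is the following.

\begin{theorem}\label{thm:upper}
Let $S\subset\Gamma$ be a nonempty finite set. For all sufficiently large $D$, with $k:=\lceil D(\log D)^2\rceil$, we have
\begin{equation}\label{eq:upper}
\big|A(D)^{-1}\,S\,A(D)\big|\le C\sum_{j=0}^{2k-1}h^0\big(X,\Sym^j\Omega_X\otimes L^2\big).
\end{equation}
In particular, $A(D)$ is finite.
\end{theorem}

Let $\cH$ be the Banach space of bounded holomorphic sections of $L$ on $M$, with the supremum norm $\|\cdot\|$. Let $\cH_k\subset\cH$ be the subspace of sections vanishing to order at least $k$ at $o$. We need two lemmas on these spaces.

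\begin{lemma}\label{lem:schwarz}
For every nonempty compact set $K'\subset M$ there are $c_1>0$ and $k_0$ such that $\log|s|^2\le-c_1k$ on $K'$ whenever $k\ge k_0$, $s\in\cH_k$ and $\|s\|\le1$.
\end{lemma}

\begin{proof}
Otherwise there are $k_i\to\infty$ and $s_i\in\cH_{k_i}$ such that the functions $u_i:=k_i^{-1}\log|s_i|^2$ satisfy $u_i\le0$ and $\sup_{K'}u_i\to0$. We have $\hess u_i\ge-\omega/k_i$. So a subsequence converges in $L^1_{\rm loc}(M)$ to a psh function $u\le0$, and $\sup_{K'}u=0$ by Hartogs' lemma. The maximum principle gives $u\equiv0$. On the other hand, on a small coordinate ball $\{|z|<1\}$ centered at $o$, the Schwarz lemma gives $u_i\le\log|z|^2+C/k_i$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:product}
Let $0<\eta\le1$, and let $x,y\in M$ be points such that
\begin{equation}\label{eq:small}
|s(x)|\le\eta\|s\|\quad\text{and}\quad|s(y)|\le\eta\|s\|\qquad\text{for all }s\in\cH_k .
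\end{equation}
If $F$ is a bounded holomorphic section of $L\boxtimes L$ on $M\times M$ that vanishes to order at least $2k$ at $(o,o)$, then $|F(x,y)|\le3\eta\sup|F|$.
\end{lemma}

\begin{proof}
Assume that $\sup|F|=1$, and identify $L_x$ isometrically with $\bC$. By the Hahn--Banach theorem, the restriction to $\cH_k$ of the evaluation $\mathrm{ev}_x$ extends to a linear form $e$ on $\cH$ of norm at most $\eta$. The linear form $J:=\mathrm{ev}_x-e$ has norm at most $2$ and vanishes on $\cH_k$. It is therefore a linear combination of the Taylor coefficients of order less than $k$ at $o$.

Apply $J$ to $F$ in the first variable, and let $f(y'):=J(F(\cdot,y'))$. Since $J$ is a finite combination of derivatives, $f$ is a holomorphic section of $L$ that vanishes to order at least $k$ at $o$. Moreover $\|f\|\le2$. So $|f(y)|\le2\eta$ by \eqref{eq:small}. Finally, $|F(x,y)-f(y)|=|e(F(\cdot,y))|\le\eta$.
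\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Write $A:=A(D)$ and $U:=U(D)$, and denote the sum in \eqref{eq:upper} by $N_k$. Since $\dim\mathbb P(\Omega_X)=2n-1$, we have $N_k\le Ck^{2n}$.

\medskip\noindent\textbf{Step 1.}
Apply Lemma~\ref{lem:schwarz} to the union of the sets $g\overline{B_0}$ with $g\in S\cup\{1\}$. Take $D$ so large that $k\ge k_0$ and $c_1k\ge D$. Let $s\in\cH_k$ with $\|s\|=1$, and let $g\in S\cup\{1\}$. The function
\[
\psi(x):=\max\Big\{\frac{D}{c_1k}\log|s(gx)|^2,\,-D\Big\}
\]
belongs to $\mathcal P(D)$, so $\psi\le-1$ on $U$. It follows that \eqref{eq:small} holds for all $x\in U$ and $y\in SU$, with
\begin{equation}\label{eq:eta}
\eta:=\exp\Big(-\frac{c_1k}{2D}\Big)\le\exp\Big(-\frac{c_1}{2}(\log D)^2\Big).
\end{equation}

\medskip\noindent\textbf{Step 2.}
For each $\lambda\in A^{-1}SA$, choose an expression $\lambda=a^{-1}gb$ with $a,b\in A$ and $g\in S$. Then choose points
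\[
x_\lambda\in aK\cap U,\qquad y_\lambda\in g(bK\cap U).
\]
The image $p_\lambda\in Z$ of $(x_\lambda,y_\lambda)$ lies in the image of $K\times\lambda K$. Let $\Phi$ be the finite symmetric set of those $h\in\Gamma$ with $d(hK,K)\le1$. If $d(p_\lambda,p_\mu)<1$, there is $h\in\Gamma$ with $d(hK,K)\le1$ and $d(h\lambda K,\mu K)\le1$. Hence $\mu\in\Phi\lambda\Phi$.

Suppose that $|A^{-1}SA|>|\Phi|^2N_k$, where the left side may be infinite. Choosing one point at a time, we obtain a set $E$ of exactly $N_k+1$ points $p_\lambda$ at mutual distance at least $1$.

\medskip\noindent\textbf{Step 3.}
Filter $H^0(Z,L\boxtimes L)$ by the order of vanishing along $\Delta$. The $j$-th graded piece embeds into $H^0(X,\Sym^j\Omega_X\otimes L^2)$. So the sections vanishing to order at least $2k$ along $\Delta$ form a subspace of codimension at most $N_k$. Consequently there is a vector $a=(a_p)_{p\in E}$ with $\max_p|a_p|=1$ such that the section $I(a)$ of Lemma~\ref{lem:interpolation} lies in this subspace.

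The pullback $F$ of $I(a)$ to $M\times M$ is bounded by $C(N_k+1)^{1/2}\le Ck^n$, and it vanishes to order at least $2k$ at $(o,o)$. By Step~1, Lemma~\ref{lem:product} applies at each point $(x_\lambda,y_\lambda)$. We obtain
\[
1=\max_{p\in E}|a_p|\le C\eta k^n .
\]
By \eqref{eq:eta}, this is impossible for large $D$. Hence $|A^{-1}SA|\le|\Phi|^2N_k$.
\end{proof}

\section{A lower bound via Monge--Amp\`ere masses}\label{sec:lower}

We keep the notation of Section~\ref{sec:upper}. We now show that $A(D)$ is large when $M$ carries a semipositive form with a small primitive or a small potential.

\begin{theorem}\label{thm:lower}
Let $\sigma$ be a smooth closed semipositive $(1,1)$-form on $M$ that is strictly positive on $B_0$. Assume that one of the following conditions holds.
\begin{enumerate}[label=\rm(\alph*)]
\item $\sigma=d\beta$ for a smooth real $1$-form $\beta$ with $\sqrt{-1}\,\beta^{1,0}\wedge\beta^{0,1}\le C\sigma$.
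\item $\sigma=\hess\rho$ for a smooth function $\rho$ with $0\le\rho(x)\le C\log(2+d(o,x))$.
\end{enumerate}
Then for every $D\ge1$ such that $A(D)$ is finite, we have
\begin{equation}\label{eq:lower}
D^n\le C\,|A(D)|\,\big(\log(2+|A(D)|)\big)^n .
\end{equation}
\end{theorem}

\begin{proof}
Write $A:=A(D)$ and $\ell:=\log(2+|A|)\ge1$.

\medskip\noindent\textbf{Step 1.}
We construct a smooth compactly supported function $v$ on $M$ such that
\begin{equation}\label{eq:v}
-D-2\le v\le0,\qquad v\le-D\ \text{ on }B_0,\qquad \hess v\ge-C_1\omega,
\end{equation}
and such that $\supp v$ has volume at most $C|A|$ and lies within distance $C|A|$ of $o$. The constant $C_1$ will not depend on $D$.

Let $K_r$ be the closed $r$-neighborhood of $K$. Fix a smooth function $0\le\chi_0\le1$ that equals $1$ on $K_1$ and has support in $K_2$. Set
\[
\chi:=1-\prod_{g\in A}(1-\chi_0\circ g^{-1}).
\]
Then $\chi=1$ on $AK_1$ and $\supp\chi\subset AK_2$. The translates of $K_2$ have bounded overlap, so $\hess\chi\le C\omega$.

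Let $V$ be the open $\frac12$-neighborhood of $AK$. The compact set $\Sigma:=\supp\chi\setminus V$ does not meet $U(D)$. So each of its points has a neighborhood on which some member of $\mathcal P(D)$ is greater than $-1$. Taking the maximum of finitely many such functions and of the constant $-D$, we get $\psi\in\mathcal P(D)$ with $\psi\ge-D$ on $M$ and $\psi>-1$ on $\Sigma$. By Richberg's approximation theorem (\cite{Ric68}, see also \cite[\S2]{Dem92}), there is a smooth $2\omega$-psh function $\psi'$ with $\psi-2\le\psi'\le\psi-1$.

Let $\widetilde{\max}$ be a regularized maximum. By this we mean a smooth convex function $\widetilde{\max}(s,t)\ge\max(s,t)$ that is nondecreasing in each variable, commutes with adding a constant to both variables, and equals $\max(s,t)$ when $|s-t|\ge1$. Define
\[
v:=\psi'\ \text{ on }V,\qquad v:=\widetilde{\max}(\psi',-4\chi)\ \text{ on }M\setminus V .
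\]
On $AK_1\setminus V\subset\Sigma$ we have $\psi'>-3$ and $\chi=1$. So $v=\psi'$ on all of $AK_1$, which is a neighborhood of $\overline V$, and $v$ is smooth. Since $\psi'\le-1$, we have $v\le0$ everywhere, and $v=0$ wherever $\chi=0$. As $B_0\subset V$, the function $v$ satisfies \eqref{eq:v}.

The set $AK_2$ is a union of $|A|$ closed balls of fixed radius. We replace $v$ by $0$ on each of its connected components that does not contain $B_0$. This preserves smoothness and \eqref{eq:v}, and gives the two bounds on $\supp v$.

\medskip\noindent\textbf{Step 2.}
Put $w:=-v\ge0$ and $\tau:=C_1\omega+\hess v$. The form $\tau$ is closed and semipositive, and $-\hess w\le\tau$. The difference $\tau^n-(C_1\omega)^n$ has a primitive supported in $\supp v$. Hence
\begin{equation}\label{eq:mass}
\int_Mw\,\tau^n\le(D+2)\int_{\supp v}\tau^n=(D+2)\int_{\supp v}(C_1\omega)^n\le CD|A| .
\end{equation}

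\begin{claim}\label{claim:step}
For $1\le q\le n$ and $T:=\sigma^{q-1}\wedge\tau^{n-q}$, we have
\[
\int_Mw^{q+1}\sigma\wedge T\le C\ell\int_Mw^q\,\tau\wedge T .
\]
\end{claim}

\begin{proof}
The form $T$ is closed and positive, of bidegree $(n-1,n-1)$.

Assume (a). By Stokes' formula and the Cauchy--Schwarz inequality for the semipositive Hermitian form that $T$ defines on $(1,0)$-forms,
\begin{align*}
\int_Mw^{q+1}\sigma\wedge T&=-(q+1)\int_Mw^q\,dw\wedge\beta\wedge T\\
&\le C\Big(\int_Mw^{q+1}\sigma\wedge T\Big)^{1/2}\Big(\int_Mw^{q-1}\sqrt{-1}\,\partial w\wedge\db w\wedge T\Big)^{1/2}.
\end{align*}
A second integration by parts gives
\[
q\int_Mw^{q-1}\sqrt{-1}\,\partial w\wedge\db w\wedge T=-\int_Mw^q\,\hess w\wedge T\le\int_Mw^q\,\tau\wedge T .
\]
The claim follows, even without the factor $\ell$.

Assume (b), and let $m:=\max_{\supp v}\rho$. By Step~1 we have $m\le C\ell$. On $\supp v$ we have $-m\le\rho-m\le0$, and also
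\[
\hess(w^{q+1})\ge(q+1)w^q\,\hess w\ge-(q+1)w^q\tau .
\]
Therefore
\[
\int_Mw^{q+1}\sigma\wedge T=\int_M(\rho-m)\,\hess(w^{q+1})\wedge T\le(q+1)\,m\int_Mw^q\,\tau\wedge T .\qedhere
\]
\end{proof}

\noindent\textbf{Step 3.}
Apply Claim~\ref{claim:step} for $q=n,n-1,\dots,1$, and then use \eqref{eq:mass}. This gives
\[
D^{n+1}\int_{B_0}\sigma^n\le\int_Mw^{n+1}\sigma^n\le C\ell^n\int_Mw\,\tau^n\le C\ell^nD|A| .
\]
Since $\int_{B_0}\sigma^n>0$, this proves \eqref{eq:lower}.
\end{proof}

\section{Product sets in acylindrically hyperbolic groups}\label{sec:groups}

\begin{definition}
A group $\Gamma$ has \emph{almost quadratic product growth} if for every $\theta\in(0,1)$ there are a finite set $S\subset\Gamma$ and a constant $c>0$ such that
\[
|ASB|\ge c\,(|A|\,|B|)^\theta
\]
for all nonempty finite sets $A,B\subset\Gamma$.
\end{definition}

In this section we prove that admissible groups have this property. The middle factor $S$ is needed, as one sees by taking for $A$ and $B$ long intervals in an infinite cyclic subgroup.

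We recall some facts from \cite{Osi16}. An isometric action of $\Gamma$ on a metric space $H$ is \emph{acylindrical} if for every $\varepsilon>0$ there are $R(\varepsilon)$ and $N(\varepsilon)$ such that, whenever $d(x,y)\ge R(\varepsilon)$, at most $N(\varepsilon)$ elements of $\Gamma$ move both $x$ and $y$ by at most $\varepsilon$. By \cite[Theorem 1.1]{Osi16}, a group acting acylindrically on a geodesic Gromov hyperbolic space has bounded orbits, or is virtually cyclic, or contains infinitely many loxodromic elements with pairwise disjoint pairs of fixed points at infinity. A group is \emph{acylindrically hyperbolic} if it has an action of the third kind.

We write $(x|y)_u:=\frac12\big(d(u,x)+d(u,y)-d(x,y)\big)$ for the Gromov product. It satisfies
\begin{equation}\label{eq:gp}
(x|y)_u+(u|y)_x=d(u,x),\qquad (x|y)_u\ge(x|y)_{u'}-d(u,u').
\end{equation}
Hyperbolicity of $H$ means that, for some $\delta>0$ and all $x,y,z,u\in H$,
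\begin{equation}\label{eq:hyp}
(x|z)_u\ge\min\{(x|y)_u,(y|z)_u\}-\delta .
\end{equation}

\begin{proposition}\label{prop:acyl}
Let $\Gamma$ be acylindrically hyperbolic. There are a set $S\subset\Gamma$ of four elements and a constant $c>0$ such that
\[
|ASB|\ge c\,\frac{|A|\,|B|}{1+\log_2|A|}
\]
for all nonempty finite sets $A,B\subset\Gamma$.
\end{proposition}

\begin{proof}
Fix an action of the third kind on $H$, and a point $p\in H$.

\medskip\noindent\textbf{Step 1.}
Choose loxodromic elements $g_1,\dots,g_4$ with pairwise disjoint pairs of fixed points at infinity. There is $\kappa>\delta$ such that
\[
(g_i^mp\,|\,g_j^mp)_p\le\kappa-\delta\qquad\text{for all }m\in\mathbb Z\text{ and }i\neq j .
\]
Put $\Lambda:=\kappa+3\delta$ and $\varepsilon:=1+4\kappa+4\delta$. Choose $m$ so large that the elements $s_i:=g_i^m$ satisfy
\[
d(p,s_ip)\ge\max\{R(\varepsilon),\,\kappa+\Lambda\},
\]
and let $S:=\{s_1,\dots,s_4\}$. By \eqref{eq:hyp}, for each $y\in H$ there is at most one $i$ with $(y|s_ip)_p>\kappa$, and at most one $i$ with $(y|s_i^{-1}p)_p>\kappa$.

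For $a\in A$, consider the four pairwise disjoint \emph{shadows}
\[
\Sh(a,i):=\{y\in H\mid (y\,|\,as_ip)_{ap}>\kappa+\delta\}.
\]
Call $i$ \emph{forward} for $a$ if $(p\,|\,as_ip)_{ap}\le\kappa$. At least three indices are forward. Among them, select one for which the number of $a'\in A$ with $a'p\in\Sh(a,i)$ is maximal, and call it \emph{heavy}. Call the other forward indices \emph{light}. There are at least two light indices.

Write $t(a):=d(p,ap)$. If $j$ is forward for $a$ and $y\in\Sh(a,j)$, then \eqref{eq:hyp} gives $(p|y)_{ap}\le\kappa+\delta$. By \eqref{eq:gp}, this says that
\begin{equation}\label{eq:forward}
(y\,|\,ap)_p\ge t(a)-\kappa-\delta .
\end{equation}

For every pair $(a,b)\in A\times B$, some index $i$ is light for $a$ and satisfies $(s_i^{-1}p\,|\,bp)_p\le\kappa$. Hence there are one index $i$ and a set $Q\subset A\times B$ with $|Q|\ge|A||B|/4$, such that $i$ has these two properties for all pairs in $Q$. Put $s:=s_i$. Fix $g\in\Gamma$, and let $A_g$ be the set of $a\in A$ such that $g=asb$ for some $b$ with $(a,b)\in Q$. Since $a$ and $g$ determine $b$, it suffices to prove that
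\begin{equation}\label{eq:mult}
|A_g|\le\lceil2\Lambda\rceil\,N(\varepsilon)\,(1+\log_2|A|).
\end{equation}

\medskip\noindent\textbf{Step 2.}
Let $z:=gp$ and $a\in A_g$. The choice of $i$ gives
\begin{equation}\label{eq:aligned}
(p\,|\,asp)_{ap}\le\kappa,\qquad (ap\,|\,z)_{asp}\le\kappa .
\end{equation}
Since $d(ap,asp)\ge\kappa+\Lambda$, it follows from \eqref{eq:gp} that
\begin{equation}\label{eq:long}
(z\,|\,asp)_{ap}\ge\Lambda,\qquad (p\,|\,ap)_{asp}\ge\Lambda .
\end{equation}
As $\Lambda>\kappa+\delta$, the inequalities \eqref{eq:hyp}, \eqref{eq:aligned} and \eqref{eq:long} give $(p|z)_{ap}\le\kappa+\delta$ and $(p|z)_{asp}\le\kappa+\delta$. In other words,
\begin{equation}\label{eq:near}
(x|z)_p\ge d(p,x)-\kappa-\delta\qquad\text{for }x\in\{ap,\,asp\}.
\end{equation}

Now let $a,a'\in A_g$ with $|t(a)-t(a')|\le1$. By \eqref{eq:aligned}, the number $d(p,asp)$ lies between $t(a)+d(p,sp)-2\kappa$ and $t(a)+d(p,sp)$, and similarly for $a'$. So $d(p,asp)$ and $d(p,a'sp)$ differ by at most $1+2\kappa$. By \eqref{eq:hyp}, any two points $x,x'$ that satisfy the inequality in \eqref{eq:near} also satisfy
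\[
d(x,x')=d(p,x)+d(p,x')-2(x|x')_p\le|d(p,x)-d(p,x')|+2\kappa+4\delta .
\]
Thus $a^{-1}a'$ moves both $p$ and $sp$ by at most $\varepsilon$. By acylindricity, at most $N(\varepsilon)$ elements $a\in A_g$ have $t(a)$ in any given interval of length $1$.

\medskip\noindent\textbf{Step 3.}
Consider the nonincreasing function
\[
f(t):=\big|\{a'\in A\mid (a'p\,|\,z)_p\ge t\}\big|\le|A| .
\]

\begin{claim}\label{claim:half}
For $a\in A_g$ we have $f(t(a)-\Lambda)\ge\max\{1,\,2f(t(a)+\Lambda)\}$.
\end{claim}

\begin{proof}
By \eqref{eq:near}, the element $a$ is itself counted by $f(t(a)-\Lambda)$.

If $(y|z)_p\ge t(a)+\Lambda$, then $(y|z)_{ap}\ge\Lambda$ by \eqref{eq:gp}. Together with \eqref{eq:long} and \eqref{eq:hyp}, this gives $(y\,|\,asp)_{ap}\ge\Lambda-\delta>\kappa+\delta$. So $f(t(a)+\Lambda)$ is at most the number of $a'\in A$ with $a'p$ in the light shadow $\Sh(a,i)$.

On the other hand, if $y$ lies in the shadow of any index that is forward for $a$, then \eqref{eq:forward}, \eqref{eq:near} and \eqref{eq:hyp} give $(y|z)_p\ge t(a)-\kappa-2\delta\ge t(a)-\Lambda$. So $f(t(a)-\Lambda)$ counts all $a'$ with $a'p$ in $\Sh(a,i)$ or in the heavy shadow. These two shadows are disjoint, and the heavy one accounts for at least as many elements as the light one.
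\end{proof}

Suppose that $t_1<\dots<t_r$ are values of $t$ on $A_g$ with $t_{j+1}-t_j\ge2\Lambda$. Claim~\ref{claim:half} gives
\[
1\le f(t_r-\Lambda)\le2^{1-r}f(t_1-\Lambda)\le2^{1-r}|A| .
\]
Hence the set $t(A_g)$ is covered by at most $1+\log_2|A|$ intervals of length $2\Lambda$. Together with Step~2, this proves \eqref{eq:mult}.
\end{proof}

\begin{proposition}\label{prop:admissible}
Admissible groups have almost quadratic product growth.
\end{proposition}

\begin{proof}
Finite groups have the property trivially, and acylindrically hyperbolic groups have it by Proposition~\ref{prop:acyl}. So it suffices to show that $\Gamma$ has the property if a normal subgroup $N$ and the quotient $\Gamma/N$ do.

Let $\theta<\theta'<1$. Choose finite sets $S_1\subset N$ and $S_2\subset\Gamma$ such that $S_1$ works for $N$, and the image $\overline{S_2}$ works for $\Gamma/N$, both with exponent $\theta'$. Put $S:=S_1S_2$.

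Let $A,B\subset\Gamma$ be nonempty and finite. Sort the cosets of $N$ dyadically by the size of their intersection with $A$. We find a number $\mu\ge1$ and a set $\overline A\subset\Gamma/N$ such that each coset in $\overline A$ contains at least $\mu$ elements of $A$, and
\[
\mu\,|\overline A|\ge\frac{|A|}{2(1+\log_2|A|)} .
\]
Choose $\nu$ and $\overline B$ for $B$ in the same way.

Every coset in $\overline A\,\overline{S_2}\,\overline B$ has the form $atbN$, with $aN\in\overline A$, $t\in S_2$ and $Nb\in\overline B$. Write $A\cap aN=aA'$ and $B\cap Nb=B'b$, where $A',B'\subset N$. The intersection of $ASB$ with this coset contains
\[
a\,\big(A'\,S_1\,(tB't^{-1})\big)\,tb,
\]
which has at least $c(\mu\nu)^{\theta'}$ elements. Summing over the cosets, we get
\[
|ASB|\ge c\,\big(\mu|\overline A|\cdot\nu|\overline B|\big)^{\theta'}\ge c\,(|A|\,|B|)^{\theta}.\qedhere
\]
\end{proof}

\section{Bigness of the cotangent bundle}\label{sec:proof}

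We now combine the three estimates. Up to logarithmic factors and arbitrarily small powers of $D$, the set $A(D)$ has at least $D^n$ elements by Section~\ref{sec:lower}. So $A(D)^{-1}SA(D)$ has at least $D^{2n}$ elements by Section~\ref{sec:groups}. If $\Omega_X$ were not big, Section~\ref{sec:upper} would allow only $D^{2n-1}$.

\subsection{A criterion for Galois coverings}

\begin{theorem}\label{thm:criterion}
Let $X$ be a smooth projective $n$-fold, and let $M\to X$ be a Galois covering whose group has almost quadratic product growth. Suppose that $M$ carries a smooth closed semipositive $(1,1)$-form $\sigma$ that is strictly positive at some point and satisfies condition {\rm(a)} or {\rm(b)} of Theorem~\ref{thm:lower}. Then $\Omega_X$ is big.
\end{theorem}

\begin{proof}
Let $L$ be as in Section~\ref{sec:upper}, and choose the ball $B_0$ so that $\sigma>0$ on it. Assume that $\Omega_X$ is not big. We first check that
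\begin{equation}\label{eq:notbig}
h^0(X,\Sym^j\Omega_X\otimes L^2)\le C(1+j)^{2n-2}.
\end{equation}
Let $\pi:P:=\mathbb P(\Omega_X)\to X$ be the projection. Choose a smooth very ample divisor $W\subset P$ such that $\mathcal O_P(W)\otimes\pi^*L^{-2}$ is ample. For $j\ge1$ the line bundle $\mathcal O_P(j)\otimes\pi^*L^2\otimes\mathcal O_P(-W)$ has no nonzero section, since otherwise $\mathcal O_P(j)$ would be the sum of an ample and an effective divisor. So $H^0(P,\mathcal O_P(j)\otimes\pi^*L^2)$ injects into the space of sections over $W$. As $\dim W=2n-2$, this gives \eqref{eq:notbig}.

Choose $\theta\in(0,1)$ with $2n\theta^2>2n-1$, and let $S$ be a finite set that works for the exponent $\theta$. By Theorem~\ref{thm:upper} and \eqref{eq:notbig}, for large $D$ the set $A(D)$ is finite and
\[
\big|A(D)^{-1}SA(D)\big|\le C\big(D(\log D)^2\big)^{2n-1}.
\]
By Theorem~\ref{thm:lower}, we have $|A(D)|\ge D^{n\theta}$ for large $D$. Therefore
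\[
\big|A(D)^{-1}SA(D)\big|\ge c\,|A(D)|^{2\theta}\ge c\,D^{2n\theta^2}.
\]
These two bounds contradict each other as $D\to\infty$.
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and~\ref{main2}}

\begin{proof}[Proof of Theorem~\ref{main}]
The manifold $X$ is projective by \cite{Gro91}. Let $\omega_X$ be a K\"ahler form such that $\omega_X=d\beta$ on the universal cover $\widetilde X$, with $\beta$ real and bounded. Then $\sqrt{-1}\,\beta^{1,0}\wedge\beta^{0,1}\le C\omega_X$. So (i) follows from Proposition~\ref{prop:admissible} and Theorem~\ref{thm:criterion}, applied to $M=\widetilde X$.

For (ii), let $f:Y\to X$ be generically finite onto its image, and let $m:=\dim Y$. Let $M$ be a connected component of $Y\times_X\widetilde X$. It is a Galois covering of $Y$ with group $\Gamma:=f_*\pi_1(Y)$. Denote by $\sigma$ and $\beta_M$ the pullbacks of $\omega_X$ and $\beta$ to $M$. They satisfy condition (a), and $\sigma$ is strictly positive at a general point.

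The group $\Gamma$ is neither finite nor virtually infinite cyclic. To see this, note that $\int_Yf^*\omega_X^m>0$, and that $\sigma^m$ is the differential of the bounded form $\beta_M\wedge\sigma^{m-1}$. If $\Gamma$ were finite, this would contradict Stokes' formula. If $\Gamma$ were virtually infinite cyclic, there would be compactly supported cut-off functions $\chi_j$ increasing to $1$ on $M$ with $\int_M|d\chi_j|$ bounded. Then $\int_M\chi_j\sigma^m$ would be bounded by Stokes' formula, whereas it tends to infinity.

The action of $\Gamma$ on a Cayley graph of the hyperbolic group $\pi_1(X)$ is acylindrical and has unbounded orbits. By the trichotomy recalled in Section~\ref{sec:groups}, the group $\Gamma$ is acylindrically hyperbolic. So $\Omega_Y$ is big by Proposition~\ref{prop:admissible} and Theorem~\ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Proposition~\ref{prop:admissible} and Theorem~\ref{thm:criterion}, it suffices to find a smooth psh function $\rho$ on $\widetilde X$ that is strictly psh somewhere and satisfies $0\le\rho\le C\log(2+d(o,\cdot))$.

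Suppose that $X$ has maximal Albanese dimension. The Albanese map lifts to a holomorphic Lipschitz map $F:\widetilde X\to\bC^q$, which is an immersion at a general point. Take $\rho:=\log(1+|F|^2)$.

Suppose that $X$ has a K\"ahler metric of nonpositive sectional curvature, and let $r$ be the distance to $o$ on $\widetilde X$ for this metric. The function $r^2$ is smooth, and $\log r$ is psh by the Hessian comparison theorem \cite{GW79}. So $\rho:=\log(1+r^2)$ is smooth and psh, and it is strictly psh near $o$.
\end{proof}

\begin{remark}
Abelian varieties show that the hypothesis on the fundamental group cannot be dropped from Theorem~\ref{main2}.

In Theorem~\ref{main}, the bundle $\Omega_X$ need not be nef. Let $X$ be a double cover of a compact ball quotient of dimension at least $2$, branched along a smooth very ample divisor. Then $X$ is K\"ahler hyperbolic, and it has the same fundamental group as the ball quotient. Along the ramification divisor, the covering involution splits off the conormal bundle, which is anti-ample, as a direct summand of $\Omega_X$.
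\end{remark}

\end{document}
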